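\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Di}{\mathcal D}
\newcommand{\Ni}{\mathcal N}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Ci}{\mathcal C}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\di}{\mathrm d}
\newcommand{\rb}{\bar\rho}
\newcommand{\jb}{\bar\jmath}

\begin{document}

\title{Equilibrium shocks of exclusion processes\\ without attractiveness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
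A shock in a one-dimensional conservative particle system is an interface between two regions of different density. It has a microscopic equilibrium if the process modulo translations has an invariant law joining the two densities. For the nearest neighbor asymmetric exclusion process, such laws were constructed by Ferrari, Kipnis and Saada, using attractiveness. We construct them without attractiveness, for finite range exclusion processes with speed change that preserve the Bernoulli measures, have a strictly concave flux and satisfy a mild irreducibility condition. All pairs of densities $0<\rho_-<\rho_+<1$ are covered. We also show that from a product initial law, every time-averaged limit seen from a suitable marker is such an equilibrium. The proof matches a one-sided bound on the dissipation of entropy with an exact formula for this dissipation in equilibrium.
\end{abstract}

\noindent
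{\it MSC 2020.} Primary: 60K35; Secondary: 82C22, 82C24, 35L67.\\
{\it Keywords.} Exclusion process with speed change, microscopic shock, interface tightness, relative entropy.

\tableofcontents

\section{Introduction}

\subsection{Equilibrium shocks}

\emph{Exclusion processes with speed change}, or driven lattice gases \cite{KLS84}, are Markov processes $(\eta_t)_{t\ge0}$ on $\Omega:=\{0,1\}^\Z$ in which particles jump to empty sites at rates that depend on their surroundings. Fix a range $R\ge1$. A \emph{bond} is a pair $b=\{i,i'\}$ with $0<i'-i\le R$, and $b$ \emph{crosses} $k$ if $i\le k<i'$. We write $\eta^b$ for $\eta$ with the values at $i$ and $i'$ exchanged, and $(\theta_k\eta)(i):=\eta(i+k)$. The generator is
\begin{equation}\label{gen}
Gf(\eta)=\sum_b c_b(\eta)\big\{f(\eta^b)-f(\eta)\big\}.
\end{equation}
Here $c_b\ge0$ depends only on the sites in $[i-R,i'+R]$, vanishes if $\eta(i)=\eta(i')$, and satisfies $c_{b+k}=c_b\circ\theta_k$. Let $\nu_u$ be the Bernoulli product measure of density $u$. The \emph{current} across $k$ and the \emph{flux} are
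\[
w_k(\eta):=\sum_{b=\{i,i'\}:\ i\le k<i'}c_b(\eta)\big(\eta(i)-\eta(i')\big),\qquad j(u):=\nu_u(w_0).
\]
The flux is a polynomial, which we regard as a function on $\R$. We make three assumptions throughout.
\begin{itemize}
\item[(A1)] For $b=\{0,1\}$, one has $c_b(\eta)+c_b(\eta^b)>0$ whenever $\eta(0)\ne\eta(1)$.
\item[(A2)] The measures $\nu_u$, $u\in[0,1]$, are invariant.
\item[(A3)] The flux $j$ is strictly concave on $[0,1]$.
\end{itemize}
A strictly convex flux reduces to this case by reflecting the lattice.

Fix $0<\rho_-<\rho_+<1$. The conservation law $\partial_tu+\partial_xj(u)=0$ has an entropy solution that jumps from $\rho_-$ to $\rho_+$ at a point moving with the Rankine--Hugoniot speed
\[
v_{\rm RH}:=\frac{j(\rho_+)-j(\rho_-)}{\rho_+-\rho_-}.
\]
It is a classical question whether such a discontinuity is also sharp on the scale of the lattice; see \cite{LPS88} for background. To formulate it, define the \emph{height function} $h=h_\eta$ by $h(0):=0$ and $h(i)-h(i-1):=\eta(i)$, and let
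\[
\Omega_{\rm sh}:=\big\{\eta:\ \lim_{i\to\pm\infty}h(i)/i=\rho_\pm\big\}.
\]
The dynamics preserve this set. For $\eta\in\Omega_{\rm sh}$, let $\xi(\eta)$ be the leftmost minimizer of $h(i)-\frac12(\rho_-+\rho_+)i$. Then $\theta_{\xi(\eta)}\eta$ is the same for all translates of $\eta$, so it represents $\eta$ modulo translations. For this way of looking at a shock, compare \cite{DGLS98}.

\begin{defi}[Equilibrium shock]
A probability measure $\mu$ on $\Omega_{\rm sh}$ is an equilibrium shock if, for the process with initial law $\mu$, the law of $\theta_{\xi(\eta_t)}\eta_t$ does not depend on $t$, and if for each local function $f$,
\begin{equation}\label{asym}
\frac1n\sum_{i=1}^nf\circ\theta_{\pm i}\underset{n\to\infty}{\longrightarrow}\nu_{\rho_\pm}(f)\qquad\text{in }L^1(\mu).
\end{equation}
\end{defi}

\begin{theorem}[Existence of equilibrium shocks]\label{T:exist}
Assume {\rm(A1)--(A3)}. For all $0<\rho_-<\rho_+<1$ there exists an equilibrium shock, under which $\xi(\eta_t)/t\to v_{\rm RH}$ in probability.
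\end{theorem}

The heuristic reason is that a macroscopic shock has to dissipate entropy at a fixed positive rate, while a profile that is spread over a distance $L$ dissipates at a rate of order $1/L$ only. The shock could also split into several smaller ones, but by concavity these would run into each other.

For the nearest neighbor asymmetric simple exclusion process, the case $\rho_-=0$ was treated in \cite{Wic85,DKPS89} and general densities by Ferrari, Kipnis and Saada \cite{FKS91}. See \cite{Fer92,DJLS93} for the description by a second class particle. For kernels of longer range, Bramson and Mountford \cite{BM02} and Bramson, Liggett and Mountford \cite{BLM02} constructed blocking measures, which correspond to $(\rho_-,\rho_+)=(0,1)$. Multilane models are studied in \cite{ABBS21}. All these processes are attractive. Outside the attractive setting, the results that we know of are exact solutions at special parameter values, such as \cite{RS04}. The difficulty is that without attractiveness there is no second class particle and no maximum principle, while the relative entropy method of \cite{Yau91} requires a smooth macroscopic solution.

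As an example, let a particle at $i$ jump to $i+1$, if that site is empty, at rate
\[
1+a\big(1-\eta(i-1)-\eta(i+2)\big),\qquad 0<|a|\le\tfrac13.
\]
This is a Katz--Lebowitz--Spohn model with Bernoulli invariant laws \cite{KLS84,HKPS01}. Its flux $u(1-u)(1+a(1-2u))$ is strictly concave. It is not attractive: the displayed rate is the rate of filling $i+1$ as well as the rate of emptying $i$, so it would have to be both increasing and decreasing in the other sites. More examples are obtained by adding to any admissible model arbitrary rates with $c_b(\eta)=c_b(\eta^b)$. This preserves (A1) and (A2) and does not change $j$.

\subsection{Limits from a product initial law}

Let $\nu$ be the product measure with density $\rho_-$ on the sites $i\le0$ and density $\rho_+$ on the sites $i\ge1$. The next theorem says that when the process starts from $\nu$, no part of the jump in density is lost in the long run.

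\begin{theorem}[Limits are equilibrium shocks]\label{T:limit}
Assume {\rm(A1)--(A3)} and let $\eta_0$ have law $\nu$. There is an integer valued process $(X_t)_{t\ge0}$, adapted to $(\eta_t)_{t\ge0}$ and an independent Poisson process, such that every weak limit point as $t\to\infty$ of
\begin{equation}\label{cesaro}
\frac1t\int_0^t\P\big[\theta_{X_s}\eta_s\in\cdot\,\big]\di s
\end{equation}
is an equilibrium shock. The expected distance travelled by $X$ up to time $t$ is $O(1+t)$.
\end{theorem}

The marker $X$ is explicit: at the Poisson times, it jumps to a nearby low point of a tilted height function. Limit points of (\ref{cesaro}) exist by compactness, so the whole issue is to determine their densities at $\pm\infty$.

\subsection{Relation to voter model interfaces}

Our results are a counterpart of interface tightness for voter models \cite{CD95}, and the plan of the proof is taken from the work of Sun, Swart and Yu \cite{SSY19} on biased voter models, which builds on \cite{SS08}. They replace duality by generator calculations for a sum in which site $i$ has a weight that is geometric in the number of ones to its left. Nonnegativity of this sum gives a one-sided bound on the number of boundaries. Comparing the bound with an exact equilibrium equation, they show that no boundaries escape to infinity in a weak limit.

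We use this plan to replace coupling. The dissipation of entropy takes the place of the number of boundaries. The one-sided bound (Lemma~\ref{L:bound}) comes from the nonnegativity of relative entropy, and the equilibrium equation is Proposition~\ref{P:equi}. Sums with geometric weights in the number of particles are our tool for controlling the densities at infinity (Section~\ref{S:weight}).

Several other ingredients have a history of their own. The entropy balance in a finite window follows Holley and Stroock \cite{HS77}. Measuring relative entropy against a shifted shock is the method of Leger \cite{Leg11} for scalar conservation laws. The link between microscopic entropy and macroscopic dissipation appears in \cite{Kos01,Var04}. Exponentials of the height function go back to G\"artner \cite{Gar88}, and Lemma~\ref{L:gen} is a weighted form of the one block estimate of \cite{GPV88}. We prove everything that we need from these ideas. From the literature we use only the standard construction of the process \cite[Chapter~I]{Lig85}, the ergodic theorem, and basic properties of entropy.

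\subsection{Some open problems}

We do not prove that the equilibrium shock is unique modulo translations, or that the averages in (\ref{asym}) and (\ref{cesaro}) can be removed. We expect both to be true. It would also be interesting to replace the Bernoulli measures in (A2) by finite range Gibbs measures, and to decide which shocks have an equilibrium when the flux has inflection points.

In Section~\ref{S:main} we derive both theorems from five auxiliary results. These are proved in Sections~\ref{S:ent} and~\ref{S:weight}.

\section{Construction of equilibrium shocks}\label{S:main}

\subsection{The marker and elementary observations}

We construct the process from Poisson clocks of a fixed rate attached to the bonds, each ring being accepted with a probability proportional to $c_b$. The local functions are a core for $G$. Formula (\ref{gen}) holds on the class $\Ci$ of continuous functions whose oscillations in the single coordinates are summable \cite[Theorem~I.3.9]{Lig85}. Unless stated otherwise, constants $C$ and constants in $O(\cdot)$ depend only on the rates and on $\rho_\pm$.

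The difference $|h_{\eta_t}(i)-h_{\eta_0}(i)|$ is at most the number of rings at bonds crossing $0$ or $i$, which is a.s.\ $o(|i|)$. Hence the four \emph{extreme densities}, that is, the $\liminf$ and $\limsup$ of $h(i)/i$ as $i\to-\infty$ and as $i\to\infty$, are a.s.\ constant in time. They are also translation invariant.

Let $s(u):=u\log u+(1-u)\log(1-u)$, so that $s''(u)=1/(u(1-u))$, and put
\[
\lambda:=\int_{\rho_-}^{\rho_+}s''(u)\di u,\qquad
\rb:=\frac1\lambda\int_{\rho_-}^{\rho_+}us''(u)\di u,\qquad
\jb:=\frac1\lambda\int_{\rho_-}^{\rho_+}j(u)s''(u)\di u.
\]
For each affine function $A$ we then have
\begin{equation}\label{affine}
\int_{\rho_-}^{\rho_+}s''(j-A)\,\di u=\lambda\big(\jb-A(\rb)\big).
\end{equation}
By (A3), $\gamma:=j(\rb)-\jb>0$. Let $V:=\max_{[0,1]}|j'|$, and fix $\eps>0$ such that $16\eps V\le\gamma$ and $[\rb-2\eps,\rb+2\eps]\subset(0,1)$.

Write $W(i):=h(i)-\rb i$. Let $\Omega_0\supset\Omega_{\rm sh}$ be the set of configurations for which $W(i)+\eps|i|$ attains its infimum over $\Z$. On $\Omega_0$, let $m=m(\eta)$ be the first minimizer in the order $0,1,-1,2,-2,\ldots$, and set $m:=0$ elsewhere. On $\Omega_0$,
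\begin{equation}\label{marker}
-W(m)\ge\eps|m|\qquad\text{and}\qquad W(i)\ge W(m)-\eps|i|\quad(i\in\Z).
\end{equation}
Let $T\ge1$ be a constant, to be chosen in Subsection~\ref{S:proof}. The \emph{marker} starts at $X_0=0$, and at the times of an independent Poisson process of rate $1/T$ it jumps by $m(\theta_{X_{t-}}\eta_t)$. The process $\zeta_t:=\theta_{X_t}\eta_t$ is Markov. With
\[
\hat Gf(\eta):=Gf(\eta)+\frac1T\big\{f(\theta_m\eta)-f(\eta)\big\},
\]
the process $f(\zeta_t)-\int_0^t\hat Gf(\zeta_s)\di s$ is a martingale for each $f\in\Ci$. We record that
\begin{equation}\label{Gh}
\hat Gh(i)=w_0-\frac{h(m)}T-w_i+\frac{h(i+m)-h(i)}T.
\end{equation}
From now on, \emph{invariant} means invariant for $(\zeta_t)_{t\ge0}$.

\begin{lemma}[Invariant laws]\label{L:inv}
If $\mu$ is invariant, then $\mu(\hat Gf)=0$ for all $f\in\Ci$. If $\mu(\hat Gf)=0$ for all local $f$, then $\mu$ is invariant.
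\end{lemma}

\begin{proof}
The first claim follows from the martingale property. For the second, let $(S_t)$ be the semigroup of $G$, and let $\mu'$ be the law of $\theta_m\eta$ under $\mu$. The identity $T\mu(Gf)=\mu(f)-\mu'(f)$ extends from the core to the domain of $G$. Differentiating $e^{-t/T}\mu(S_tf)$ therefore gives
\[
\mu=e^{-t/T}\mu S_t+\frac1T\int_0^te^{-s/T}\mu'S_s\,\di s.
\]
Conditioning on the last Poisson time shows that the law $\mu_t$ of $\zeta_t$, started from $\mu$, is given by the same expression with $\mu'_{t-s}$ in place of $\mu'$. Gronwall's lemma for the total variation distance yields $\mu_t=\mu$.
\end{proof}

Call a probability measure $\mu$ \emph{regular} if $\mu(\Omega_0)=1$ and $\mu(|m|)<\infty$. We write $\E$ for expectation under the measure at hand. For regular $\mu$, the mean rate at which the marker descends is
\[
\alpha(\mu):=\E\big[w_0-W(m)/T\big].
\]
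If $\mu$ is also invariant, let $\Ii$ be the $\sigma$-field of $\mu$-a.s.\ invariant subsets of $\Omega$, and define a random affine function $A$ by
\begin{equation}\label{Adef}
J:=\E\big[w_0-h(m)/T\,\big|\,\Ii\big],\qquad v:=\E\big[m/T\,\big|\,\Ii\big],\qquad A(u):=J+vu.
\end{equation}
Thus $v$ is the speed of the marker, $J$ is the current across it, and $\alpha(\mu)=\E[A(\rb)]$.

For finite measures $P,Q$, let
\[
H(P|Q):=\int\log\frac{\di P}{\di Q}\,\di P-P(\Omega)+Q(\Omega),
\]
with $H(P|Q):=\infty$ unless $P\ll Q$. This functional is jointly lower semicontinuous, it is the increasing limit of its values on finite windows, and it dominates $\int(\sqrt{\di P}-\sqrt{\di Q})^2$. We write $\Ent$ for Shannon entropy. Let $\mu^b$ and $\mu'$ be the laws of $\eta^b$ and $\theta_m\eta$ under $\mu$. The \emph{dissipation} and, for regular $\mu$, the \emph{net dissipation} are
\begin{gather*}
\Di(\mu):=\sum_b\Di_b(\mu),\qquad \Di_b(\mu):=H(c_b\mu\,|\,c_b\mu^b),\\
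\Ni(\mu):=\Di(\mu)+\frac1T\big\{H(\mu'|\mu)-\Ent(m\,|\,\theta_m\eta)\big\}.
\end{gather*}

We need two simple estimates. Let $b=\{k,k+1\}$. The measure $(\sqrt{\di\mu}-\sqrt{\di\mu^b})^2$ is symmetric under $\eta\mapsto\eta^b$ and vanishes on $\{\eta(k)=\eta(k+1)\}$, so by (A1) its mass is at most $C\Di_b(\mu)$. By Cauchy--Schwarz, for bounded measurable $g$,
\begin{equation}\label{hell}
\big|\E[g(\eta^b)-g(\eta)]\big|\le C\,\Di_b(\mu)^{1/2}\,\E\big[g(\eta)^2+g(\eta^b)^2\big]^{1/2}\qquad(b=\{k,k+1\}).
\end{equation}
Next, since $\sum_ke^{-|k|/T}\le3T$, we have $\Ent(m)\le\E|m|/T+\log(3T)$. By (\ref{marker}), $\eps\E|m|/T\le\alpha(\mu)+\|w_0\|_\infty$. Hence
\begin{equation}\label{Nlow}
\Ni(\mu)\ge\Di(\mu)-\Delta_T\big(\alpha(\mu)\big),\qquad
\Delta_T(\alpha):=\frac{\alpha+\|w_0\|_\infty}{\eps T}+\frac{\log(3T)}T.
\end{equation}

\subsection{Proof of Theorems~\ref{T:exist} and \ref{T:limit}}\label{S:proof}

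Start the process from $\nu$, and for $0<\beta\le1$ let
\[
\mu_\beta:=\int_0^\infty\beta e^{-\beta t}\,\P[\zeta_t\in\cdot\,]\,\di t.
\]
The first three results concern entropy.

\begin{lemma}[Finite dissipation]\label{L:finite}
If $\mu$ is regular and invariant, then $\Di(\mu)$ and $H(\mu'|\mu)$ are finite.
\end{lemma}

\begin{lemma}[One-sided bound]\label{L:bound}
The expected distance travelled by $X$ up to time $t$ is $O(1+t)$. The measures $\mu_\beta$ are regular, $\sup_\beta\mu_\beta(|m|)<\infty$, and
\[
\Ni(\mu_\beta)\le\lambda\big(\jb-\alpha(\mu_\beta)\big).
\]
\end{lemma}

\begin{proposition}[Equilibrium equation]\label{P:equi}
Let $\mu$ be regular and invariant. Assume that a.s.\ the limits $l:=\lim_{i\to-\infty}h(i)/i$ and $r:=\lim_{i\to\infty}h(i)/i$ exist and are zeros of $j-A$. Then
\[
\Ni(\mu)=\E\Big[\int_l^rs''(j-A)\,\di u\Big].
\]
If $(l,r)=(\rho_-,\rho_+)$ a.s., then \eqref{asym} holds.
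\end{proposition}

The remaining two are proved with weighted sums.

\begin{lemma}[Densities at infinity]\label{L:roots}
If $\mu$ is regular and invariant, then a.s.\ all four extreme densities are zeros of $j-A$.
\end{lemma}

\begin{lemma}[Descent under small dissipation]\label{L:small}
There exist $\de>0$ and $C_1<\infty$, not depending on $T$, such that each regular invariant $\mu$ with $\Di(\mu)\le\de^4$ satisfies
\[
\alpha(\mu)\ge j(\rb)-\gamma/4-C_1/T.
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{T:exist} and \ref{T:limit}]
Put $\alpha_0:=\jb+\gamma/2=j(\rb)-\gamma/2$. With $\de$ and $C_1$ as in Lemma~\ref{L:small}, choose $T$ so large that
\begin{equation}\label{Tchoice}
C_1/T<\gamma/4,\qquad\Delta_T(\alpha_0)\le\de^4,\qquad
\Delta_T(\alpha)<\lambda(\alpha-\jb)\quad\text{for all }\alpha\ge\alpha_0.
\end{equation}

\emph{Step 1: passing to the limit.} Take any sequence $\beta\downarrow0$. By Lemma~\ref{L:bound}, the laws of $(\eta,m)$ under $\mu_\beta$ converge on $\Omega\times\Z$ along a subsequence. The set $\{(\eta,k):\eta\in\Omega_0,\ m(\eta)=k\}$ is closed, since for each $k$ it is defined by local conditions. The limit is therefore the law of $(\eta,m(\eta))$ under a regular measure $\mu$. For local $f$,
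\begin{equation}\label{abel}
\mu_\beta(\hat Gf)=\beta\big(\mu_\beta(f)-\nu(f)\big).
\end{equation}
As $\hat Gf$ is a bounded continuous function of $(\eta,m)$, Lemma~\ref{L:inv} shows that $\mu$ is invariant.

Along our subsequence, $\Di$ and $H(\mu'|\mu)$ are lower semicontinuous, and so is $\alpha$, because $-W(m)\ge0$. The term $\Ent(m|\theta_m\eta)$ is the infimum of the conditional entropies of $m$ given finitely many coordinates of $\theta_m\eta$. Each of these converges, since $\mu_\beta(|m|)$ is bounded, so this term is upper semicontinuous. Lemma~\ref{L:bound} now gives
\begin{equation}\label{Psi}
\Psi(\mu)\le0,\qquad\text{where}\quad\Psi(\mu):=\Ni(\mu)+\lambda\big(\alpha(\mu)-\jb\big).
\end{equation}

\emph{Step 2: decomposition.} Consider the invariant events
\[
B_1:=\{A(\rb)<\alpha_0,\ |v|\le V\},\quad
B_2:=\{A(\rb)<\alpha_0,\ |v|>V\},\quad
B_3:=\{A(\rb)\ge\alpha_0\}.
\]
Whenever $\mu(B_k)>0$, the measure $\pi_k:=\mu(\,\cdot\,|B_k)$ is regular and invariant, with the same function $A$. By Lemma~\ref{L:finite}, $c_b\pi_k\ll c_b\pi_k^b$ and $\pi_k'\ll\pi_k$. Thus $c_b\pi_k$ and $c_b\pi_k^b$ both live on $\{\eta:\eta^b\in B_k\}$, while $\pi_k'$ and $\pi_k$ both live on $B_k$. In particular, $\theta_m\eta$ determines $k$. Each term of $\Ni$ is therefore additive, and
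\begin{equation}\label{add}
\Psi(\mu)=\sum_k\mu(B_k)\Psi(\pi_k).
\end{equation}

Suppose that $\mu(B_2)>0$. On $B_2$ the function $j-A$ is strictly monotone on $[0,1]$, so the four extreme densities coincide by Lemma~\ref{L:roots}. Proposition~\ref{P:equi} gives $\Ni(\pi_2)=0$. Since $\alpha(\pi_2)\le\alpha_0$, formulas (\ref{Nlow}) and (\ref{Tchoice}) imply $\Di(\pi_2)\le\de^4$. But then Lemma~\ref{L:small} gives $\alpha(\pi_2)>\alpha_0$. Hence $\mu(B_2)=0$.

If $\mu(B_3)>0$, then $\alpha(\pi_3)\ge\alpha_0$, and $\Psi(\pi_3)>0$ by (\ref{Nlow}) and (\ref{Tchoice}).

On $B_1$, the function $j-A$ exceeds $\gamma/2$ at $\rb$ and has Lipschitz constant at most $2V$ on $[0,1]$. It is therefore positive on $[\rb-\eps,\rb+\eps]$, and by concavity it has at most one zero in $[0,1]$ on each side of $\rb$. By (\ref{marker}), the extreme densities at $+\infty$ are at least $\rb-\eps$ and those at $-\infty$ are at most $\rb+\eps$. Lemma~\ref{L:roots} shows that the limits $l<\rb<r$ exist and are the two zeros. So $j-A$ is positive on $(l,r)$ and negative on $[0,1]\setminus[l,r]$. If $\mu(B_1)>0$, then by Proposition~\ref{P:equi} and (\ref{affine}),
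\[
\Psi(\pi_1)=\pi_1\Big(\int_l^rs''(j-A)\,\di u-\int_{\rho_-}^{\rho_+}s''(j-A)\,\di u\Big)
=\pi_1\Big(\int_{[l,r]\triangle[\rho_-,\rho_+]}s''|j-A|\,\di u\Big).
\]
This is nonnegative, and it vanishes only if $(l,r)=(\rho_-,\rho_+)$ a.s. Comparing with (\ref{Psi}) and (\ref{add}), we find that $\mu(B_1)=1$ and $\mu(\Omega_{\rm sh})=1$.

\emph{Step 3: conclusion.} Proposition~\ref{P:equi} gives (\ref{asym}). For the process started from $\mu$, the law of $\theta_{\xi(\eta_t)}\eta_t=\theta_{\xi(\zeta_t)}\zeta_t$ is constant, so $\mu$ is an equilibrium shock. Since $A(\rho_\pm)=j(\rho_\pm)$, we have $v=v_{\rm RH}$, and $X_t/t\to v_{\rm RH}$ by the ergodic theorem. As $\xi(\eta_t)-X_t=\xi(\zeta_t)$ is stationary, Theorem~\ref{T:exist} follows.

Finally, let the measures (\ref{cesaro}) converge to $\bar\mu$ along a sequence $t\to\infty$. They are bounded by $e\mu_{1/t}$. Hence $\bar\mu\le e\mu$ for a limit $\mu$ as above, so $\bar\mu$ lives on $\Omega_{\rm sh}$ and satisfies (\ref{asym}). Under (\ref{cesaro}), the mean of $|m|$ is bounded and the mean of $\hat Gf$ tends to zero for each local $f$. As in Step~1, $\bar\mu$ is invariant. This proves Theorem~\ref{T:limit}.
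\end{proof}

\section{The entropy balance}\label{S:ent}

\subsection{Proof outline and two preparations}

We apply $\hat G$ to the logarithm of the marginal of $\mu$ on $\Lambda_n:=(-n,n]\cap\Z$. The interior of the window produces the net dissipation, and its ends produce an entropy flux. The first lemma identifies this flux, and the second describes $\mu$ near the ends.

\begin{lemma}[Entropy flux]\label{L:flux}
There is a local function $\psi$ such that
\begin{equation}\label{grad}
d(\eta):=\sum_{b:\ \min b=0}\big\{c_b(\eta^b)-c_b(\eta)\big\}=\psi(\theta_1\eta)-\psi(\eta).
\end{equation}
The function $q(u):=s'(u)j(u)-\nu_u(\psi)$ extends continuously to $[0,1]$ and satisfies $q'=s'j'$ on $(0,1)$.
\end{lemma}

\begin{proof}
Expand $d=\sum_I\hat d(I)\sigma_I$, where $\sigma_I:=\prod_{i\in I}(2\eta(i)-1)$. Since exchanges preserve $\nu_{1/2}$, we have $\hat d(\emptyset)=0$, and for finite $I\ne\emptyset$,
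\[
\sum_k\hat d(I-k)=\sum_k\nu_{1/2}\big(\sigma_I\cdot d\circ\theta_k\big)=\nu_{1/2}(G\sigma_I)=0.
\]
So $d$ is a linear combination of differences $\sigma_{I+k}-\sigma_I$, which gives (\ref{grad}).

Let $\nu_{u,u'}$ be the product measure with density $u$ on the sites $i\le0$ and $u'$ on the others. Sum the translates of (\ref{grad}) over a long interval and integrate against $\nu_{u,u'}$. Bonds that do not cross $0$ contribute nothing, and we get
\[
\nu_{u'}(\psi)-\nu_u(\psi)=(u'-u)\sum_{b\text{ crosses }0}\nu_{u,u'}(c_b^{10}-c_b^{01}),
\]
where $c_b^{10}$ and $c_b^{01}$ denote $c_b$ with the values on $b$ set to $10$ and $01$. As $u'\to u$, the sum tends to $j(u)/(u(1-u))$. Thus the derivative of $\nu_u(\psi)$ is $s''j$, and $q'=s'j'$. Continuity at the endpoints follows from $j(0)=j(1)=0$.
\end{proof}

Let $U^L_i:=(h(i+L)-h(i))/L$. Given measurable functions $l,r:\Omega\to[0,1]$, we say that $\mu$ has \emph{local densities} $(l,r)$ if
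\begin{equation}\label{locdens}
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\E\big[|U^L_{-i}-l|+|U^L_i-r|\big]=0.
\end{equation}

\begin{lemma}[Local equilibrium]\label{L:loceq}
Let $\mu$ have local densities $(l,r)$, and let $\Di(\mu)<\infty$. There is a set $\mathcal S$ of positive integers, of density one, with the following property. For all integers $k<k'$ and $k''$, and all $y\in\{0,1\}^{k'-k}$,
\[
\P\big[\eta|_{(n+k,n+k']}=y\ \big|\ \eta|_{(-n+k'',n+k]}\big]\longrightarrow\nu_r(y)\quad\text{in }L^1\qquad(n\to\infty,\ n\in\mathcal S).
\]
The same holds if we also condition on $m$. The mirror statements hold near $-n$, with $l$ in place of $r$.
\end{lemma}

\begin{proof}
Let $e_i^+$ be the supremum of $|\E[g\cdot(\eta(i+1)-r)]|$ over all $|g|\le1$ that depend only on the sites $\le i$. By (\ref{hell}), we can move $\eta(i+1)$ to any site of $(i,i+L]$, so
\[
e_i^+\le\E|U_i^L-r|+C\sum_{k=i+1}^{i+L-1}\Di_{\{k,k+1\}}(\mu)^{1/2}.
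\]
Hence the Ces\`aro means of $e_i^+$ tend to zero. The same is true for the mirror quantities $e_i^-$. So there is a set $\mathcal S$ of density one along which $e^\pm_{n+k}\to0$ for every $k$.

Let $\mathcal F_n$ be generated by $\eta|_{(-n+k'',n+k]}$. These $\sigma$-fields contain any given finite window eventually, so $\E[f|\mathcal F_n]\to f$ in $L^1$ for each integrable $f$. Taking for $g$ the sign of $\E[\eta(n+k+1)-r\,|\,\mathcal F_n]$ proves the claim for $k'=k+1$. Longer patterns follow by conditioning on one site at a time. Since $\P[m=k_0|\mathcal F_n]\to1_{\{m=k_0\}}$ in $L^1$ for each $k_0$, conditioning on $m$ does not change the limit.
\end{proof}

\subsection{Proof of Lemma~\ref{L:finite}}

We prove a stronger statement, which also covers the measures $\mu_\beta$. Let $\mu^{(n)}$ be the marginal of $\mu$ on $\Lambda_n$, and let $g_n(\eta):=\log\mu^{(n)}(\eta|_{\Lambda_n})$.

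\begin{lemma}[Balance in a window]\label{L:window}
Let $\mu$ be regular, and assume that for some $\beta\ge0$ one has $\mu(\hat Gf)=\beta(\mu(f)-\nu(f))$ for all local $f$. Then
\begin{equation}\label{nonneg}
\E\big[\hat Gg_n\big]\ge\E\big[\hat G\log\nu^{(n)}\big],
\end{equation}
and $\Di(\mu)$ and $H(\mu'|\mu)$ are finite. If $\mu$ has local densities $(l,r)$, then along $\mathcal S$,
\begin{equation}\label{balance}
\E\big[\hat Gg_n\big]\longrightarrow-\Ni(\mu)+\E\Big[q(l)-q(r)+\frac mT\big(s(r)-s(l)\big)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Apply the assumption to the indicator $f$ of $\{g_n=-\infty\}$. The left side is nonnegative and the right side is nonpositive, so both vanish. Thus a.s.\ no transition leads into this set, and the set is empty if $\beta>0$. We may therefore use $g_n$ as a test function. For $\beta=0$, both sides of (\ref{nonneg}) are zero. For $\beta>0$, their difference is
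\[
\beta\big\{H(\mu^{(n)}|\nu^{(n)})+H(\nu^{(n)}|\mu^{(n)})\big\}\ge0.
\]
Since
\begin{equation}\label{lognu}
\log\nu^{(n)}=s'(\rho_+)h(n)-s'(\rho_-)h(-n)+\text{const},
\end{equation}
formula (\ref{Gh}) shows that the right side of (\ref{nonneg}) is bounded in $n$.

\emph{Decomposition.} Put $Y_b:=g_n(\eta^b)-g_n(\eta)$. Call $b$ \emph{interior} if $|\min b|\le n-3R$, and call the other bonds that meet $\Lambda_n$ \emph{boundary bonds}. For interior $b$, the rate $c_b$ depends only on the sites of $\Lambda_n$, and
\[
\E[c_bY_b]=-\Di_{b,n}+\E\big[c_b(\eta^b)-c_b(\eta)\big],
\]
where $\Di_{b,n}$ is $\Di_b(\mu)$ computed on $\Lambda_n$. By (\ref{grad}),
\begin{equation}\label{interior}
\sum_{b\text{ interior}}\E[c_bY_b]=-\sum_{b\text{ interior}}\Di_{b,n}+\E\big[\psi\circ\theta_{n-3R+1}-\psi\circ\theta_{-n+3R}\big].
\end{equation}
The number of boundary bonds is bounded. Each of them satisfies $\E[e^{Y_b}]\le2$, because $\eta^b|_{\Lambda_n}$ is either $\eta|_{\Lambda_n}$ or its image under a fixed bijection. For the marker jump, the chain rule gives
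\begin{align}
\E\big[g_n(\theta_m\eta)-g_n(\eta)\big]={}&-H(\mu'^{(n)}|\mu^{(n)})
+\Ent\big(m\,\big|\,(\theta_m\eta)|_{\Lambda_n}\big)-\Ent\big(m\,\big|\,\eta|_{\Lambda_n}\big)\notag\\
&+\sum_k\P[m=k]\Big\{\Ent\big(\eta|_{\Lambda_n}\big|m=k\big)-\Ent\big(\eta|_{k+\Lambda_n}\big|m=k\big)\Big\}.\label{jump}
\end{align}
The expression in braces is at most $|k|\log2$ in absolute value, and $\Ent(m)<\infty$. Altogether,
\[
\sum_{b\text{ interior}}\Di_{b,n}+\frac1TH(\mu'^{(n)}|\mu^{(n)})
\]
is bounded in $n$. It increases to $\Di(\mu)+H(\mu'|\mu)/T$, which is therefore finite.

From now on assume that $\mu$ has local densities, and let $n\to\infty$ in $\mathcal S$. By Lemma~\ref{L:loceq}, (\ref{interior}) tends to $-\Di(\mu)+\E[\nu_r(\psi)-\nu_l(\psi)]$.

\emph{The marker jump.} The first line on the right of (\ref{jump}) tends to $-H(\mu'|\mu)+\Ent(m|\theta_m\eta)$. For fixed $k>0$, compare both windows in the second line with their union, adding one site at a time. By Lemma~\ref{L:loceq}, each of the $k$ sites on the right contributes $-\E[s(r)|m=k]$ in the limit, and each of the $k$ sites on the left contributes $-\E[s(l)|m=k]$. So the expression in braces tends to $k\,\E[s(r)-s(l)|m=k]$. The same holds for $k<0$. By dominated convergence, the second line tends to $\E[m(s(r)-s(l))]$.

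\emph{The boundary bonds.} We first show that the variables $c_bY_b$ are uniformly integrable. For their positive parts this follows from $\E[e^{Y_b}]\le2$. Let $n':=n+4R$ and $Y'_b:=g_{n'}(\eta^b)-g_{n'}(\eta)$. As $b$ is interior for $\Lambda_{n'}$,
\[
\E\big[c_b(e^{Y_b'}-1-Y_b')\big]\le\Di_b(\mu)\longrightarrow0,
\]
so $\E[c_b|Y'_b|]\to0$. Since $g_n\ge g_{n'}$, we have $-Y_b\le|Y_b'|+g_n(\eta)-g_{n'}(\eta)$. Together with $\E[e^{g_n-g_{n'}}]\le2^{8R}$, this takes care of the negative parts.

For $b$ near $n$, the quantity $e^{Y_b}$ is a ratio of conditional probabilities of two patterns on $(n-4R,n]$. Fix $\kappa>0$. On $\{\kappa\le r\le1-\kappa\}$, Lemma~\ref{L:loceq} shows that $Y_b$ equals $s'(r)$ times the change in the number of particles in $\Lambda_n$, up to an error that tends to zero in probability. On this event, $\sum_bc_bY_b+s'(r)w_n\to0$ in probability, the sum being over the boundary bonds near $n$. The probability that $r\notin[\kappa,1-\kappa]$ and $c_b\ne0$ is at most $2\kappa+o(1)$. Using uniform integrability and letting $\kappa\downarrow0$, we see that these bonds contribute $-\E[s'(r)j(r)]$, where $s'j:=0$ at $0$ and $1$. Likewise, the bonds near $-n$ contribute $\E[s'(l)j(l)]$. Adding all contributions gives (\ref{balance}).
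\end{proof}

\subsection{Proof of Lemma~\ref{L:bound}}

Let $H_t(i)$ be $W_{\eta_0}(i)$ minus the net number of particles that have crossed $i$ from left to right by time $t$. Then $H_t$ and $W_{\eta_t}$ differ by a constant. Since $\rho_-<\rb<\rho_+$, there is a $\kappa>0$ with $\sum_i\E[e^{-\kappa H_0(i)}]<\infty$. Moreover, $H_0(i)-H_t(i)$ is at most the number of rings at bonds crossing $i$, which is Poisson and independent of $\eta_0$. By Jensen's inequality,
\[
\E\big[-\min_iH_t(i)\big]\le\frac1\kappa\log\sum_i\E\big[e^{-\kappa H_t(i)}\big]\le C(1+t).
\]
The process $H_t(X_t)$ starts at $0$. It changes by $W(m)\le-\eps|m|$ when the marker jumps, and otherwise makes steps of size one at a bounded rate. Hence
\[
\frac\eps T\int_0^t\E|m(\zeta_s)|\,\di s\le C(1+t).
\]
This bounds the distance travelled, and it gives $\sup_\beta\mu_\beta(|m|)<\infty$. Since $\mu_\beta(\Omega_{\rm sh})=1$, the measures $\mu_\beta$ are regular.

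For fixed $t$, the law of $\theta_i\eta_t$ tends to $\nu_{\rho_\pm}$ as $i\to\pm\infty$, by (A2) and the Feller property. Shifting by $X_t$ changes $U_i^L$ by at most $(|X_t|/L)\wedge1$. Therefore $\mu_\beta$ has local densities $(\rho_-,\rho_+)$, and by (\ref{abel}), Lemma~\ref{L:window} applies.

Define a deterministic affine function $A_\beta$ as in (\ref{Adef}), with expectations under $\mu_\beta$ in place of conditional expectations. By (\ref{Gh}) and Lemma~\ref{L:loceq}, $\E[\hat Gh(\pm n)]\to(A_\beta-j)(\rho_\pm)$ along $\mathcal S$. We insert this, (\ref{lognu}) and (\ref{balance}) into (\ref{nonneg}). Using $q'=s'j'$, we obtain
\[
\Ni(\mu_\beta)\le-\int_{\rho_-}^{\rho_+}s'(j-A_\beta)'\,\di u+\Big[s'(j-A_\beta)\Big]_{\rho_-}^{\rho_+}
=\int_{\rho_-}^{\rho_+}s''(j-A_\beta)\,\di u.
\]
Since $A_\beta(\rb)=\alpha(\mu_\beta)$, the claim follows from (\ref{affine}).\qed

\subsection{Proof of Proposition~\ref{P:equi}}

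We first show that $(l,r)$ are local densities. Both are $\Ii$-measurable. Average the identity $\E[\hat Gh(i)]=0$ over $1\le i\le n$. The average of $h(i+m)-h(i)$ is bounded by $|m|$ and tends a.s.\ to $mr$, so (\ref{Gh}) gives
\[
\frac1n\sum_{i=1}^n\E[w_i]\longrightarrow\E[J+vr]=\E[j(r)].
\]
Fix $L\ge4R$. By (\ref{hell}) and Lemma~\ref{L:finite}, the total variation distance between $\mu$ and its symmetrization over the block $(i,i+L]$ tends to zero as $i\to\infty$. Comparing sampling with and without replacement, we get
\[
\limsup_{i\to\infty}\big|\E[w_{i+2R}]-\E[j(U_i^L)]\big|\le C/L.
\]
Also, $\frac1n\sum_{i=1}^nU_i^L\to r$ a.s. It follows that
\[
\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\E\big[j(r)+j'(r)(U_i^L-r)-j(U_i^L)\big]\le C/L.
\]
By (A3), the expression under the expectation is a nonnegative continuous function of $(r,U_i^L)\in[0,1]^2$ that vanishes only on the diagonal. This and the same argument on the left prove (\ref{locdens}).

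We can now use (\ref{balance}), whose left side is zero. Conditioning on $\Ii$, we find
\[
\Ni(\mu)=\E\big[q(l)-q(r)+v(s(r)-s(l))\big]=\E\Big[-\int_l^rs'(j-A)'\,\di u\Big].
\]
Integration by parts gives the stated formula. The boundary terms vanish, also at $0$ and $1$, because $l$ and $r$ are zeros of the polynomial $j-A$.

If $(l,r)=(\rho_-,\rho_+)$, then by Lemma~\ref{L:loceq} the average over $1\le i\le n$ of the laws of $\theta_{\pm i}\eta$ tends to $\nu_{\rho_\pm}$. Apply this to the local function $|L^{-1}\sum_{k=1}^Lf\circ\theta_k-\nu_{\rho_\pm}(f)|$ and let $L\to\infty$ to get (\ref{asym}).\qed

\section{Weighted sums}\label{S:weight}

\subsection{Generator calculations}

Let $0<\de\le1$. A \emph{$\de$-profile} is a function $\varphi:\Z\to\R$ with $\varphi(0)=0$ whose slopes $u_i:=\varphi(i)-\varphi(i-1)$ satisfy
\[
0\le u_i-u_{i+1}\le\de^2,\qquad u_{-i}=2\ \text{ and }\ u_i=-1\quad\text{for all large }i.
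\]
Given such a profile, define
\[
Z:=\sum_ie^{-\de(h(i)-\varphi(i))},\qquad
\Phi:=-\frac1\de\log Z,\qquad
p_i:=\frac1Ze^{-\de(h(i)-\varphi(i))}.
\]
Thus each particle lowers the weight of all sites to its right by the factor $e^{-\de}$, and $\Phi$ is a smoothed minimum of $h-\varphi$. The terms of $Z$ decay exponentially, uniformly in $\eta$, and $Z\ge1$. Hence $\Phi\in\Ci$ and $\Phi\le0$. We have
\begin{equation}\label{pratio}
p_{i-1}=p_ie^{\de(\eta(i)-u_i)}.
\end{equation}
Since $|\eta(i)-u_i|\le2$ and $\sum_ip_i=1$, this implies $p_i\le2\de$.

The next lemma says that where there is little dissipation, the configuration near the minimum is in equilibrium at the density given by the slope of $\varphi$. No assumption on the density under $\mu$ is needed.

\begin{lemma}[Drift of the weighted sum]\label{L:gen}
Put $\mathcal E:=G\Phi-w_0+\sum_ip_ij(u_i)$. For each $\kappa>0$ there is a $\de_0>0$ such that the following holds for all $\de\le\de_0$ and all probability measures $\mu$.
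\begin{itemize}
\item[{\rm(i)}] If $\Di(\mu)\le\de^4$, then $\E|\mathcal E|\le\kappa$ for every $\de$-profile.
\item[{\rm(ii)}] If $\Di(\mu)<\infty$, then there is an $M=M(\mu,\de)$ such that $\E\big[(|\mathcal E|-C\sum_{|i|\le M}p_i)^+\big]\le\kappa$ for every $\de$-profile.
\end{itemize}
\end{lemma}

\begin{proof}
An exchange at $b=\{i,i'\}$ adds $\eta(i')-\eta(i)$ to $h(k)$ for each $k$ crossed by $b$. If $b$ crosses $0$, then the same amount is afterwards subtracted from all heights, which does not affect the weights $p_k$. A Taylor expansion gives
\begin{equation}\label{GPhi}
G\Phi=w_0-\sum_ip_iw_i+O(\de).
\end{equation}
Since $p_k\le2\de$, we also see that $p_i(\eta^b)=p_i(\eta)(1+O(\de^2))$ if $b$ does not cross $i$.

Choose $\chi:\Z\to[0,1]$ with $|\chi_{i+1}-\chi_i|\le\de^2$, such that the sum of $\Di_b(\mu)$ over the bonds within distance $1/\de$ of the support of $\chi$ is at most $\de^4$. In case (i) we take $\chi\equiv1$. In case (ii) we can arrange that $\chi_i=1$ for $|i|>M$, for a suitable $M$. By (\ref{GPhi}), it suffices to prove that
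\begin{equation}\label{goal}
\E\Big|\sum_i\chi_ip_i\big(w_i-j(u_i)\big)\Big|\longrightarrow0\qquad(\de\downarrow0),
\end{equation}
uniformly in $\mu$, $\varphi$ and $\chi$.

Let $f_i$ be functions with $|f_i|\le1$, let $1\le k<1/\de$, and put $b_i:=\{i+k,i+k+1\}$. This bond does not cross $i$. Applying (\ref{hell}) to $g=p_if_i$, and then Cauchy--Schwarz to the sum over $i$, we get
\begin{equation}\label{swap}
\Big|\sum_i\chi_i\E\big[p_i\{f_i(\eta^{b_i})-f_i(\eta)\}\big]\Big|
\le C\de^2+C\sum_i\chi_i\E[p_i^2]^{1/2}\Di_{b_i}(\mu)^{1/2}\le C\de^2.
\end{equation}

For finite $I\subset\Z$, write $Q_i^I:=\prod_{k\in I}(\eta(i+k)-u_i)$. We claim that for $I\ne\emptyset$ and small $\de$,
\begin{equation}\label{mono}
\Big|\E\sum_i\chi_ip_iQ_i^I\Big|\le C_I\de.
\end{equation}
Since $\chi_i$, $u_i$ and $\log p_i$ have increments of size $O(\de)$, we may shift the index and assume that $\min I=0$. Let $I':=I\setminus\{0\}$. By (\ref{pratio}) and summation by parts, with errors that depend on $I$,
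\begin{align*}
\de\sum_i\chi_ip_iQ_i^I&=\sum_i\chi_i(p_{i-1}-p_i)Q_i^{I'}+O(\de^2)\\
&=\sum_ip_i\big(\chi_{i+1}Q_{i+1}^{I'}-\chi_iQ_i^{I'}\big)+O(\de^2)
=\sum_i\chi_ip_i\big(Q_i^{I'+1}-Q_i^{I'}\big)+O(\de^2).
\end{align*}
We pass from $I'$ to $I'+1$ by moving its elements one step to the right, beginning with the largest. Each move is an exchange of the kind in (\ref{swap}). This proves (\ref{mono}).

Fix $L$, and expand
\[
f(\eta,u):=\Big(\frac1L\sum_{k=1}^Lw_k(\eta)-j(u)\Big)^2
\]
in the products $\prod_{k\in I}(\eta(k)-u)$. The coefficients are polynomials in $u$. The coefficient of the empty product is $L^{-2}\sum_{k,k'=1}^L\operatorname{Cov}_{\nu_u}(w_k,w_{k'})$, with the covariances extended to real $u$ as polynomials. These vanish identically for $|k-k'|\ge4R$, so this coefficient is at most $C/L$ on $[-1,2]$. By (\ref{mono}),
\[
\E\sum_i\chi_ip_if(\theta_i\eta,u_i)\le C/L+C_L\de.
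\]
Replacing $w_i$ by $L^{-1}\sum_{k=1}^Lw_{i+k}$ changes the sum in (\ref{goal}) by at most $C_L\de$. By Cauchy--Schwarz, the left side of (\ref{goal}) is therefore at most $C_L\de+(C/L+C_L\de)^{1/2}$. Let $\de\downarrow0$ and then $L\to\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{L:roots}}

We treat $r_*:=\liminf_{i\to\infty}h(i)/i$. The argument uses that $\mu$ is invariant, that $\E|m|<\infty$, and that $\Di(\mu)<\infty$ (Lemma~\ref{L:finite}). It uses neither (A3) nor the particular definition of $m$. It can therefore be applied after interchanging particles and holes, which replaces $(j-A)(u)$ by $-(j-A)(1-u)$, and after reflecting the lattice, which replaces $j-A$ by $-(j-A)$. This covers the other three extreme densities. In this subsection, constants may depend on $\mu$ and $T$.

Suppose that $(j-A)(r_*)\ne0$ with positive probability. Then there are $-1<u'<u<2$, a number $a>0$ and a sign $\sigma$ such that the invariant event
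\[
B:=\big\{u'<r_*<u,\ \ \sigma(j-A)\ge a\text{ on }[u',u]\big\}
\]
has positive probability. We will show that on $B$, a suitable stationary function of $\Phi$ has a drift of fixed sign.

\emph{The test function.} Given $\de$, $n$ and $n'>n+3\de^{-2}+1$, define a $\de$-profile as follows. Its slope is $u$ on $[0,n]$. To the left of $0$, the slope changes in steps of $\de^2$ until it reaches $2$. To the right of $n$, it changes in the same way until it reaches $u'$, stays at $u'$ up to $n'$, and then changes until it reaches $-1$. The last step of each change may be smaller.

Let $M$ be as in Lemma~\ref{L:gen}(ii). The sum $\sum_{i\le M}e^{-\de(h(i)-\varphi(i))}$ is bounded uniformly in $\eta,n,n'$. So we can choose $z$, independent of $n$ and $n'$, such that
\begin{equation}\label{near}
\sum_{i\le M}p_i\le\de\qquad\text{on }\{\Phi\le-z\}.
\end{equation}
Let $F$ be a smooth function with $0\le F'\le1$ and $|F''|\le\de$, such that $F'=0$ on $[-z,\infty)$ and $F'=1$ on $(-\infty,-z-2/\de]$. Below, $o(1)$ denotes terms that tend to zero as $\de\downarrow0$, uniformly in $n$ and $n'$.

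\emph{Its drift.} Put $U:=\sum_ip_iu_i$. The height function of $\theta_m\eta$ is $h(\cdot+m)-h(m)$, so
\begin{align*}
\Phi(\theta_m\eta)-\Phi(\eta)&=-h(m)-\frac1\de\log\sum_ip_ie^{-\de(\varphi(i)-\varphi(i-m))}\\
&=-h(m)+mU+O\big(|m|\wedge\de m^2\big).
\end{align*}
This increment is at most $3|m|$ in absolute value, and $\sum_b|\Phi(\eta^b)-\Phi(\eta)|\le C$. Therefore
\[
\hat GF(\Phi)=F'(\Phi)\hat G\Phi+O\big(\de+|m|\wedge\de m^2\big).
\]
Since $\mu(\,\cdot\,|B)$ is invariant, $\E[1_B\hat GF(\Phi)]=0$. By Lemma~\ref{L:gen}(ii) and (\ref{near}),
\begin{equation}\label{drift}
\E\Big[1_BF'(\Phi)\Big\{w_0-\frac{h(m)}T+\frac mTU-\sum_ip_ij(u_i)\Big\}\Big]=o(1).
\end{equation}

\emph{Averaging the marker.} Let $g$ be $F'(\Phi)$ or $F'(\Phi)U$. Then $|g|\le2$ and
\[
\sum_b|g(\eta^b)-g(\eta)|\le C\de,\qquad|g(\theta_m\eta)-g(\eta)|\le C\de|m|.
\]
For the stationary process, this gives $\E|g(\zeta_s)-g(\zeta_0)|\le C\de s$. If $f\in L^1(\mu)$ and $\E[f|\Ii]=0$, then for each fixed $t$,
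\[
\E[1_Bgf]=\frac1t\int_0^t\E\big[1_B(\zeta_0)g(\zeta_s)f(\zeta_s)\big]\di s
=\E\Big[1_B(\zeta_0)g(\zeta_0)\frac1t\int_0^tf(\zeta_s)\di s\Big]+o(1).
\]
By the $L^1$ ergodic theorem, the last expectation is small for large $t$, uniformly in $g$. Hence $\E[1_Bgf]=o(1)$. In (\ref{drift}) we may thus replace $w_0-h(m)/T$ by $J$ and $m/T$ by $v$, which yields
\begin{equation}\label{drift2}
\E\Big[1_BF'(\Phi)\sum_ip_i(j-A)(u_i)\Big]=o(1).
\end{equation}

\emph{The contradiction.} By (\ref{near}), the sites $i\le0$ contribute $O(\de)$ to (\ref{drift2}). For $0<i\le n'$, we have $\sigma(j-A)(u_i)\ge a$ on $B$. Since $r_*>u'$ on $B$ and $Z\ge1$, the weight $\sum_{i>n'}p_i$ tends to zero on $B$ as $n'\to\infty$. Since $r_*<u$ on $B$, we also have there
\[
\Phi\le\min_{0\le i\le n}\big(h(i)-ui\big)\underset{n\to\infty}{\longrightarrow}-\infty.
\]
Letting first $n'\to\infty$ and then $n\to\infty$ in (\ref{drift2}), and using that $J$ and $v$ are integrable, we obtain $a\mu(B)\le o(1)$. This is false for small $\de$.\qed

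\subsection{Proof of Lemma~\ref{L:small}}

Let $\de:=\de_0$ be given by Lemma~\ref{L:gen} for $\kappa=\gamma/8$. Define $\varphi_\infty$ by $\varphi_\infty(0)=0$ and the slopes
\[
u_i=\rb-\big((\de^2i)\wedge2\eps\big)\vee(-2\eps).
\]
Then $\rb i-\varphi_\infty(i)\ge2\eps|i|-C_2$, with $C_2$ depending only on $\de$ and $\eps$. Let $\varphi\le\varphi_\infty$ be a $\de$-profile that has these slopes for $|i|\le n$. By (\ref{marker}), on $\Omega_0$,
\[
h(i)-\varphi(i)\ge W(m)+\eps|i|-C_2\qquad(i\in\Z).
\]
This has two consequences. First, $\sum_{|i|>n}p_i\to0$ a.s.\ as $n\to\infty$. Second, $-\Phi\le C_1-W(m)$, with $C_1$ depending only on $\de$ and $\eps$. Since $\Phi\le0$ everywhere,
\[
\Phi(\theta_m\eta)-\Phi(\eta)\le C_1-W(m).
\]
Invariance and Lemma~\ref{L:gen}(i) now give
\[
0=\E[\hat G\Phi]\le\alpha(\mu)-\E\sum_ip_ij(u_i)+\frac\gamma8+\frac{C_1}T.
\]
For $|i|\le n$, we have $j(u_i)\ge j(\rb)-2\eps V\ge j(\rb)-\gamma/8$. Letting $n\to\infty$ proves the lemma.\qed

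\end{document}
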